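# Invariant Measures for Loop Groups and a Canonical Measure on the Moduli Space of $G$-Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The aim of this paper is to answer, at every positive integral level, Pickrell's question of whether the invariant measures of a loop group project to canonical measures on moduli spaces of holomorphic $G$-bundles. There is one projection for each disc in a closed Riemann surface, and it depends on the disc. We prove that the invariant measure has a domain Markov property, and we deduce that the projections converge as the disc fills the surface. The limit is the only measure which is a mixture of projections from every disc. It is absolutely continuous, and the $L^2$ inner product which it defines on nonabelian theta functions is preserved, up to scale, by the Hitchin connection.

## §0. General Introduction

Throughout, $K$ is a simply connected compact Lie group with simple Lie algebra $\mathfrak k$, $G$ is its complexification, $k\ge1$ is an integer, and $\Sigma$ is a closed Riemann surface of genus at least two. We write $\mathcal M$ for the moduli space of semistable $G$-bundles on $\Sigma$, and $\mathcal L$ for the positive generator of the Picard group of the moduli stack. The sections of $\mathcal L^k$ are the theta functions of level $k$; they form a finite dimensional space $\mathcal V_k(\Sigma)$. Our general reference for loop groups is [PS].

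### §0.1. A conjecture and its correct form.

Let $\Delta_r=\{|z|<r\}$ and $\Delta=\Delta_1$. Let $\mathcal P$ be the group of holomorphic maps $\{1<|z|\le\infty\}\to G$, and let $\mathcal N$ be the subgroup defined by $g(\infty)=1$.

In [Pi1] Pickrell constructed an analogue of Haar measure on a completion of the loop group. He conjectured that flag spaces carry invariant measures of every positive level, with values in line bundles. For the Grassmannian these were constructed by Baverez [Bav]. In coordinates, the measure of level $k$ is a probability measure $\mu$ on $\mathcal N$; see (1.3.2).

A *disc* in a Riemann surface is a holomorphic embedding $\varphi$ of a neighborhood of $\bar\Delta$. For a disc in $\Sigma$, put $D=\varphi(\bar\Delta)$ and $S=\Sigma\setminus\varphi(\Delta)$. Fix a unitary connection $A$ on $S$. Using $g\in\mathcal N$ as a transition function on a collar outside $D$, we obtain a holomorphic bundle on $\Sigma$. Thus the invariant measure projects to a measure $\nu_{\varphi,A}$ on $\mathcal M$ with values in $|\mathcal L|^{-2k}$ (§2.1). If $A$ is flat with holonomy $\rho$, we write $\nu_{\varphi,\rho}$.

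Pickrell expected such projections to be canonical, and at level zero to equal the symplectic volume ([Pi1], Part III, §0.3 and (2.2.9)). This is the first of the two main conjectures in his survey [Pi2], and the projection is proposed again in [Bav]. As it stands the expectation fails. If we replace $\varphi(z)$ by $\varphi(\epsilon z)$, the transition function $g(z/\epsilon)$ tends to $1$ on a fixed annulus. So for $A=0$ the projections concentrate at the trivial bundle.

The remedy is to take large discs. Let $\delta(\varphi)$ be the infimum of those $\delta$ for which every homomorphism $\pi_1S\to K$ is the holonomy of a smooth flat connection form on $S$ of $L^2$ norm less than $\delta$. For example, $\delta(\varphi_n)\to0$ if the discs contain a fixed disc and the areas of their complements tend to zero.

**(0.1.1) Theorem.** *(a) Up to a positive multiple, there is exactly one nonzero finite positive measure $m_\Sigma$ on $\mathcal M$, with values in $|\mathcal L|^{-2k}$, with the following property: for every disc $\varphi$ there is a finite positive measure $Z_\varphi$ on $\operatorname{Hom}(\pi_1S,K)$ such that*
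$$m_\Sigma=\int\nu_{\varphi,\rho}\,dZ_\varphi(\rho).$$

*(b) If $\delta(\varphi_n)\to0$, then for any choice of the $A_n$ the measures $\nu_{\varphi_n,A_n}$ converge weakly, after normalization, to $m_\Sigma$.*

*(c) $m_\Sigma$ is absolutely continuous with respect to the symplectic volume.*

*(d) The formula*
$$\langle\Psi,\Psi\rangle_\Sigma=\int_{\mathcal M}|\Psi|^2\,dm_\Sigma$$
*defines an inner product on $\mathcal V_k(\Sigma)$. Parallel transport for the Hitchin connection preserves these inner products up to scale.*

The main new fact about $\mu$ is a Markov property, Theorem (3.1.1). It says that if $g$ is distributed according to $\mu$, then in law $g=p\,g'\,p(\infty)^{-1}$. Here $g'$ is distributed according to the invariant measure of an arbitrary smaller disc, and $p\in\mathcal P$ is independent of $g'$. For abelian $K$ this is the Markov property of the Gaussian free field.

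### §0.2. Basic intuition.

In Chern-Simons theory the norm of a theta function is written as a formal integral over all connections on $\Sigma$,
$$\int|\Psi(A)|^2e^{-k\|A\|^2}\,\mathcal DA\tag{0.2.1}$$
(see [ADW], [GK], [Ga]). If we condition on the restriction of $A$ to $S$, what remains is invariant under unitary gauge transformations of $D$, so it ought to be $\mu$. Part (a) of the theorem is therefore a Dobrushin-Lanford-Ruelle characterization of the image in $\mathcal M$ of the formal measure in (0.2.1).

The proof concerns the convex set $C(\varphi)$ of normalized mixtures of the $\nu_{\varphi,A}$. It has three steps.

1. The set $C(\varphi)$ shrinks when the disc grows. This is the Markov property. It holds because an outward Sugawara operator obeys a maximum principle on unitarily invariant functions.
2. The set $C(\varphi)$ is small when $\delta(\varphi)$ is small. This is a Cauchy estimate.
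3. One can make $\delta(\varphi)$ small by pinching $S$ at finitely many points, using a logarithmic cutoff as in the Mermin-Wagner theorem. Pinchings along disjoint arcs can be performed simultaneously, and this forces all of them to give the same limit.

### §0.3. Earlier work, and contents.

The connection is due to Hitchin [Hi], to Axelrod, Della Pietra and Witten [ADW], and to Tsuchiya, Ueno and Yamada [TUY]. We use the definition in [TUY]; see [La] for the comparison. Its unitarity has been approached through tensor categories, operator algebras and degeneration; see [Ki], [BDH], [Gui] and [An]. In genus zero, Ramadas [Ra] and Belkale [Be] expressed the invariant metric by integrals over configuration spaces. What is new in (d) is that, at each level, the metric is the $L^2$ metric of a canonical positive measure on $\mathcal M$ itself.

Gawędzki [Ga] formally reduced (0.2.1) to a finite dimensional integral for $K=SU(2)$, using the $G/K$ sigma model. For that group the sigma model was constructed by Guillarmou, Kupiainen and Rhodes [GKR]. We do not compare $m_\Sigma$ with their formulas, and we do not treat level zero.

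In §1 we convert theta functions into functionals on the vacuum module, and in §2 we define the projections. The Markov property is proved in §3. Parts (a)–(c) of the theorem are proved in §4, and part (d) in §5.

## §1. Theta Functions and the Vacuum Module

### §1.1. Gauge transformations.

Let $X\mapsto X^*$ be the antilinear map of $\mathfrak g$ which equals $-1$ on $\mathfrak k$. Normalize the invariant form $(\cdot,\cdot)$ so that long roots have square length $2$.

By a *form* on a Riemann surface $U$ we mean a $\mathfrak g$-valued $(0,1)$-form $A=a\,d\bar z$. It determines a holomorphic bundle $E_A$, through $\bar\partial+A$, and a unitary connection $d+A-A^*$. It is *flat* if $F_A=\partial_za+\partial_{\bar z}a^*+[a,a^*]$ vanishes. A map $h:U\to G$ acts by $h\cdot A=hAh^{-1}-(\bar\partial h)h^{-1}$. For $\xi:U\to\mathfrak g$ put
$$\|A\|^2=\frac1\pi\int_U(a,a^*)\,dx\,dy,\qquad c(\xi,A)=\frac1\pi\int_U(\partial_z\xi,a)\,dx\,dy .$$
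Both are conformally invariant. For a path $h_t$ from $1$ to $h$, put
$$\lambda=\exp\int_0^1c(\dot h_th_t^{-1},h_t\cdot A)\,dt.\tag{1.1.1}$$
A holomorphic function $\Psi$ of $A$ *has level $k$* if $\Psi(h\cdot A)=\lambda^k\Psi(A)$ for all compactly supported paths.

**(1.1.2) Lemma.** *Let $U$ be compact, possibly with boundary.*

*(a) If the path is unitary, then $|\lambda|^2=e^{\|h\cdot A\|^2-\|A\|^2}$.*

*(b) If $h_t=e^{ts}$, where $s=s^*$ vanishes on $\partial U$, and if $h\cdot A$ is flat, then $|\lambda|^2\ge e^{\|h\cdot A\|^2-\|A\|^2}$.*

*Proof.* Let $A_t=h_t\cdot A$ and $\xi=\dot h_th_t^{-1}$. Let $\lambda_t$ be (1.1.1) with upper limit $t$, and put $f(t)=\log|\lambda_t|^2-\|A_t\|^2$. Then
$$f'=\frac2\pi\operatorname{Re}\int\big[(\partial_z\xi,a_t)+(\partial_{\bar z}\xi+[a_t,\xi],a_t^*)\big]dx\,dy .$$
This vanishes if $\xi^*=-\xi$. In case (b), integration by parts gives $f'=-\frac2\pi\int(s,F_{A_t})$ and $f''=-4\|\bar\partial s+[A_t,s]\|^2$. Thus $f$ is concave and $f'(1)=0$. //

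We use the following standard facts about $\Sigma$ (see [ADW], [Ga], [KNR], [LS], [Rn]).

- The elements of $\mathcal V_k(\Sigma)$ are functions of level $k$ on the space of $L^4$ forms, gauge transformations being of class $W^{1,4}$.
- There is an integer $j\ge2$ such that $\mathcal L^{jk}$ descends to a very ample bundle on $\mathcal M$. Fix a basis $\Theta=(\Theta_1,\dots,\Theta_N)$ of $\mathcal V_{jk}(\Sigma)$. Then $\Theta(A)\ne0$ exactly when $E_A$ is semistable, and $[\Theta]$ embeds $\mathcal M$ in $\mathbb P^{N-1}$.
- Smooth stable forms are dense, and each is carried to a flat form by some $e^s$ with $s=s^*$.

Flat forms are compact modulo unitary gauge transformations. So the last fact and (1.1.2) give, for each $\Psi\in\mathcal V_k(\Sigma)$,
$$|\Psi(A)|^2\le Ce^{k\|A\|^2}.\tag{1.1.3}$$

### §1.2. Surfaces with boundary.

Let $U$ be $\bar\Delta$ or $S$. A form or gauge transformation on $U$ is *admissible* if it is smooth on $U$ and real analytic near $\partial U$. Since $G$ is 2-connected, an admissible $h$ is joined to $1$ by an admissible path. The path can be taken unitary, or trivial on $\partial U$, if $h$ is.

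**(1.2.1) Lemma.** *(a) Every admissible form can be written $A=h\cdot A'$, where $A'$ vanishes near $\partial U$, and $h$ is admissible, trivial on $\partial U$, and as close to $1$ in $W^{1,4}$ as we please. For a real analytic family this can be done continuously in the parameter, with a locally fixed collar.*

*(b) For every admissible $A$ there is an admissible $s=s^*$, vanishing on $\partial U$, such that $e^s\cdot A$ is flat.*

*(c) Every smooth flat form is unitarily equivalent to admissible forms arbitrarily close to it. Locally on $\operatorname{Hom}(\pi_1U,K)$ there are real analytic families of admissible flat forms $A_\rho$ with holonomy $\rho$.*

*Proof.* (a) In a collar with boundary $|z|=1$, write $A=a(z,\bar z)d\bar z$ with $a(z,w)$ holomorphic. Solve $\partial_w\hat h=-a\hat h$ with $\hat h(z,1/z)=1$. Put $h=\hat h\big(z,\,1/z+\chi\cdot(\bar z-1/z)\big)$. Here $\chi$ is a cutoff equal to $1$ near $\partial U$, supported in an $\epsilon$-collar, with gradient $O(1/\epsilon)$.

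(b) Donaldson proved that on a holomorphic bundle over a compact Riemann surface with boundary, every Hermitian metric on the boundary extends uniquely to a flat metric ([Do], Theorem 1). His heat flow preserves the structure group, so this gives a smooth $s$. Near a boundary point write $e^s\cdot A=u\cdot0$ with $u$ unitary, and $A=h\cdot0$ as in (a). Then $\gamma=u^{-1}e^sh$ is holomorphic and unitary on the boundary, so it extends by reflection. Hence $e^{2s}=(\gamma h^{-1})^*\gamma h^{-1}$ is analytic.

(c) Flat bundles, and their universal family, are real analytic. Approximate a smooth trivialization by an analytic one. //

### §1.3. The vacuum module and the invariant measure.

Let $V=\bigoplus_{n\ge0}V(n)$ be the integrable vacuum module of level $k$, with its unitary structure. Its unit vacuum vector $\Omega$ is killed by $\mathfrak g[z]$. Let $\mathcal H$ be the Hilbert completion, let $\hat V=\prod V(n)$, and let $\sigma(x)$ be the coefficient of $\Omega$ in $x$.

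Choose an orthonormal basis $J^a$ of $i\mathfrak k$, and write $J^a_l=J^az^l$. With $\check h$ the dual Coxeter number, the Sugawara operators are
$$L_n=\frac1{2(k+\check h)}\sum_{a,l}:\!J^a_{n-l}J^a_l\!:\,.\tag{1.3.1}$$
For $v=\sum v_nz^{n+1}$ put $T(v)=\sum v_nL_n$. Then $[T(v),\xi]=-v\xi'$, and $L_n\Omega=0$ for $n\ge-1$.

Let $V_{hyp}$ be the Fréchet space of $x\in\hat V$ with $r^{L_0}x\in\mathcal H$ for all $r<1$. A functional $\psi$ is *analytic* if it is continuous on $V_{hyp}$, that is, if $\psi\circ r^{L_0}$ is bounded on $\mathcal H$ for some $r>1$.

For an analytic loop $\xi$ one has $\|\xi x\|\le C\|(1+L_0)^{1/2}x\|$. For $r<r'$ close to $1$ this gives $\|r^{L_0}\xi^nr'^{-L_0}\|\le C^n(n/(r'-r))^{n/2}$. Hence the exponential series converges on $V_{hyp}$ and on analytic functionals, and the central extension of $L_{an}G$ acts on both (compare [GW]). We write $\tilde\gamma$ for a lift of $\gamma$, taken unitary when $\gamma$ is.

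For $g\in\mathcal N$ put $x_g=g\Omega\in V_{hyp}$. An analytic loop $u$ acts on $g$ by the Birkhoff factorization $ug=(u\cdot g)g_+$ on a collar outside the circle. This action is defined when $\sigma(\tilde ux_g)\ne0$, and then $\tilde ux_g=\sigma(\tilde ux_g)x_{u\cdot g}$.

Call a function $F$ on a complex vector space a *density* if $F(\zeta x)=|\zeta|^2F(x)$ for $\zeta\in\mathbb C$.

**(1.3.2) Theorem** (Baverez [Bav], Theorem 1.1). *There is a unique probability measure $\mu$ on $\mathcal N$ which is quasi-invariant under $L_{an}K$ with $d\mu(u\cdot g)=|\sigma(\tilde ux_g)|^2d\mu(g)$. Thus, for Borel densities $F\ge0$ on $V_{hyp}$,*
$$\int F(\tilde ux_g)\,d\mu(g)=\int F(x_g)\,d\mu(g),\qquad u\in L_{an}K .$$

In [Bav] the measure is written on the opposite disc, and the Radon-Nikodym derivative is expressed through the Kähler potential $\log\|x_g\|^2$. Invariance under constant loops follows from the uniqueness statement there.

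**(1.3.3) Lemma.** *(a) For analytic $\psi$ we have $\int|\psi(x_g)|^2d\mu=\|\psi\|^2$. In particular $\int\|r^{L_0}x_g\|^2d\mu=\operatorname{tr}r^{2L_0}<\infty$ for $r<1$.*

*(b) Let $Y\subset\mathcal N$ be Borel, and let $\mathfrak a\subset L_{pol}\mathfrak k$ be a finite dimensional subspace. Suppose that for each $g\in Y$ we have $e^\xi\cdot g\notin Y$ for almost all $\xi$ in some neighborhood of $0\in\mathfrak a$. Then $\mu(Y)=0$.*

*Proof.* (a) The functionals $\sigma\circ\tilde u$, for $u\in L_{pol}K$, are square integrable and span the graded dual of $V$. On this irreducible module the $L^2$ product is invariant, so it is the given one. Now sum over homogeneous components.

(b) As $\xi\to0$, we have $e^\xi\cdot g\to g$, and the Radon-Nikodym derivative tends to $1$ in $L^1$. So $\mu(Y\cap e^{-\xi}Y)\to\mu(Y)$. By Fubini's theorem and dominated convergence, the averages of this function over small balls in $\mathfrak a$ tend to zero. //

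### §1.4. The vector attached to a form on the disc.

For admissible $B$ on $\bar\Delta$, define $x(B)\in\mathcal H$ by $x(0)=\Omega$ and the Ward identity
$$\frac d{dt}\Big|_{t=0}x(e^{t\xi}\cdot B)=\big(\xi|_{S^1}+k\,c(\xi,B)\big)x(B).\tag{1.4.1}$$
This is Mickelsson's description of the central extension [Mi]. By Stokes' theorem the boundary term in the coboundary of $c$ cancels the central term. So (1.4.1) defines an action, on pairs $(B,x)$, of the simply connected group of admissible maps $\bar\Delta\to G$. This group is transitive on forms, and the stabilizer of $0$ consists of holomorphic maps, which fix $\Omega$. Hence $x(B)$ is well defined.

The vector $x(B)$ depends holomorphically on $B$ and lies in the cone $\mathcal C=\tilde L_{an}G\cdot\Omega$. At level $jk$ the corresponding vector is $x(B)^{\otimes j}$. A flat $B$ has the form $u\cdot0$ with $u$ unitary, so (1.1.2) and (1.2.1)(b) give
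$$\|x(B)\|^2\le e^{k\|B\|^2},\quad\text{with equality if $B$ is flat.}\tag{1.4.2}$$

Suppose that $g\in\mathcal N$ continues holomorphically across the circle, and extend it further to a smooth map $\hat g$ on $\bar\Delta$. Integrating (1.4.1) along a path of such maps gives
$$x(\hat g\cdot0)=\lambda^kx_g.\tag{1.4.3}$$
All small compactly supported forms arise in this way. It follows that $x(r_*B)=r^{L_0}x(B)$ for compactly supported $B$ and $r<1$, where $r_*$ is the pushforward by $z\mapsto rz$. We use this rule to define $x(B)\in\hat V$ for every smooth compactly supported form on $\mathbb C$.

**(1.4.4) Lemma.** *Let $R>1$. Let $f$ be a function of level $k$ on the smooth compactly supported forms in $\Delta_R$, with $|f(B)|^2\le Ce^{k\|B\|^2}$. Then there is a unique analytic functional $\psi$ with $f(B)=\psi(x(B))$ for $B$ compactly supported in $\Delta$. For $r<R$,*
$$\|\psi\circ r^{L_0}\|^2\le C\operatorname{tr}(r/R)^{2L_0}.$$

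*Proof.* By (1.2.1)(a), every line in $\mathcal C$ contains $x(B)$ for some $B$ compactly supported in $\Delta$. Two such forms give the same line only if they differ by a compactly supported gauge transformation. Hence $f(R_*B)=\hat f(x(B))$, where $\hat f$ is holomorphic and homogeneous of degree one on $\mathcal C$.

Every line also contains $x(B)$ with $B$ flat. Approximating this $B$ as in (1.2.1)(a), and using (1.4.2), we obtain $|\hat f(x)|^2\le C\|x\|^2$ on $\mathcal C$.

By the Borel-Weil theorem ([Ku], Chapter 8), $\hat f$ agrees on the orbit of the polynomial loop group with a linear functional $\sum\psi_n$, where $\psi_n\in V(n)^*$. We claim that
$$\hat f(\zeta^{L_0}x_g)=\sum\zeta^n\psi_n(x_g),\qquad g\in\mathcal N,\ |\zeta|<1 .$$
The $n$th Taylor coefficient of the left side is a holomorphic function of $g$ of weight $n$. It therefore depends only on the $n$-jet of $g$ at $\infty$. Every jet is the jet of a polynomial loop, which proves the claim.

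Average the square modulus over $|\zeta|=t$ and integrate against $\mu$. By (1.3.3)(a) we get $\sum t^{2n}\|\psi_n\|^2\le C\operatorname{tr}t^{2L_0}$. Now take $\psi=\sum R^{-n}\psi_n$. It is unique because $\mathcal C$ spans a dense subspace of $V_{hyp}$. //

### §1.5. Two applications.

First let $\varphi$ be a disc in $\Sigma$, let $A$ be admissible on $S$, and let $\Psi\in\mathcal V_k(\Sigma)$. There is a unique analytic functional $\psi_{\varphi,A}$ such that
$$\Psi(A+\varphi_*B)=\psi_{\varphi,A}(x(B))\tag{1.5.1}$$
for admissible $B$ on $\bar\Delta$. Indeed (1.2.1)(a) reduces us to forms vanishing near $\partial D$, and then (1.1.3) allows us to apply (1.4.4).

The bounds are locally uniform in analytic families of $A$. Since $x_g$ is the limit in $V_{hyp}$ of the vectors $r^{L_0}x_g\in\mathcal C$, the value $\psi_{\varphi,A}(x_g)$ is continuous in such families. For the same reason $\psi_{\varphi,\zeta A}(x_g)$ is entire in $\zeta$.

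Let $h_t$ be an admissible path on $S$. Extend it over $D$ and compare (1.1.1) with (1.4.1). This gives
$$\psi_{\varphi,h\cdot A}\circ\tilde h=\lambda^k\psi_{\varphi,A}.\tag{1.5.2}$$
Here $\lambda$ is computed on $S$, and $\tilde h$ is the lift of the boundary loop determined by the path.

Second, let $\omega$ be a disc in $\mathbb C$. By (1.4.2), Lemma (1.4.4) applies to each component of $B\mapsto x(\omega_*B)$. We obtain a continuous map $U_\omega:V_{hyp}\to\hat V$ with $U_\omega x(B)=x(\omega_*B)$. If $\omega(\bar\Delta)\subset\Delta$, it is continuous into $\mathcal H$.

Apply (1.4.1) to a map $\xi$ which is holomorphic off a compact subset of $\omega(\Delta)$. We find that $U_\omega\circ(\xi\circ\omega)=\xi\circ U_\omega$. This has two consequences. If $p$ is a $G$-valued holomorphic map near $\mathbb P^1\setminus\omega(\Delta)$, then
$$U_\omega\circ\widetilde{p\circ\omega}\in\mathbb C^*\,p\circ U_\omega.\tag{1.5.3}$$
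Also, since $U_\omega\Omega=\Omega$, the restriction of $U_\omega$ to $V$ is the usual change of coordinate operator, followed by the translation $e^{\omega(0)L_{-1}}$ ([FB], Chapter 6). Hence for a smooth family of discs
$$\tfrac d{dt}U_{\omega_t}=U_{\omega_t}\circ T(v_t),\qquad v_t=\dot\omega_t/\omega_t'.\tag{1.5.4}$$

## §2. Projections to the Moduli Space

### §2.1. Definition.

Put $\alpha=2/j\le1$. We trivialize $|\mathcal L|^{2k}$ over $\mathcal M$ by $|\Theta|^\alpha$, so that bundle-valued measures become ordinary measures. Then $|\Psi|^2$ corresponds to the continuous function $f_\Psi=(|\Psi^j|/|\Theta|)^\alpha$.

Let $\theta_{\varphi,A}$ be the $\mathbb C^N$-valued functional attached to $\Theta$ by (1.5.1), at level $jk$. Put $y_A(g)=\theta_{\varphi,A}(x_g^{\otimes j})$. If $A$ vanishes near $D$, then (1.4.3), applied on a slightly larger disc, shows that $y_A(g)$ is a nonzero multiple of the value of $\Theta$ at the bundle $E_A(g)$ obtained by gluing with $g$. For admissible $A$ and $f\in C(\mathcal M)$, define
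$$\nu_{\varphi,A}(f)=e^{-k\|A\|^2}\int f([y_A(g)])\,|y_A(g)|^\alpha\,d\mu(g).\tag{2.1.1}$$

For some $r<1$ we have $|y_A(g)|^\alpha\le C\|r^{L_0}x_g\|^2$, so this measure is finite by (1.3.3)(a). As a bundle-valued measure it does not depend on $\Theta$. The same lemma gives
$$\nu_{\varphi,A}(f_\Psi)=e^{-k\|A\|^2}\|\psi_{\varphi,A}\|^2.\tag{2.1.2}$$

**(2.1.3) Proposition.** *(a) $\nu_{\varphi,u\cdot A}=\nu_{\varphi,A}$ for admissible unitary $u$. Hence $\nu_{\varphi,\rho}$ is well defined. It is weakly continuous in $\rho$.*

*(b) Each $\nu_{\varphi,A}$ equals $\tau\nu_{\varphi,\rho}$ for some $\rho$ and some $0<\tau\le1$.*

*(c) $\nu_{\varphi,A}$ is nonzero and absolutely continuous.*

*Proof.* The invariance in (a) follows from (1.5.2), (1.1.2)(a) and (1.3.2). Continuity follows from (1.2.1)(c) and dominated convergence. Part (b) follows from (1.2.1)(b), (1.5.2) and (1.1.2)(b).

For (c) we may assume that $A$ vanishes near $D$. Fix $g$, put $E=E_A(g)$, and consider the family of bundles with transition functions $e^\xi g$, for $\xi\in L_{pol}\mathfrak k$. We claim that its Kodaira-Spencer map $L_{pol}\mathfrak k\to H^1(\Sigma,\operatorname{ad}E)$ is onto.

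By Serre duality, a real linear functional on $H^1$ is the real part of the pairing with a holomorphic $\operatorname{ad}E$-valued one-form $\Phi$. In the exterior frame on the collar, write $\Phi=\sum\Phi_nz^n\,dz/z$. The functional vanishes on $L_{pol}\mathfrak k$ exactly when $\Phi_{-n}=\Phi_n^*$ for all $n$. The quadratic differential $(\Phi,\Phi)$ is holomorphic across $D$, so its coefficient of $(dz/z)^2$ is zero. That coefficient is $\sum(\Phi_n,\Phi_n^*)$. Hence $\Phi=0$, which proves the claim.

Let $Z\subset\mathcal M$ be a Borel null set. In a versal deformation of $E$, almost every bundle is stable with class outside $Z$. Let $Y_n$ be the set of $g$ for which $E_A(g)$ is either not stable or has class in $Z$, and for which the loops of degree at most $n$ already map onto $H^1$. Then $\mu(Y_n)=0$ by (1.3.3)(b). Taking the union over $n$ proves (c). //

Write $\bar\nu$ for the normalization of $\nu$ to a probability measure. Let $C(\varphi)$ be the set of averages of the $\bar\nu_{\varphi,\rho}$ against probability measures on $\operatorname{Hom}(\pi_1S,K)$. By (2.1.3) it is convex and weakly compact, it contains every $\bar\nu_{\varphi,A}$, and its members are absolutely continuous.

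## §3. The Markov Property

### §3.1. Statement.

The group $\mathcal P$ acts on $\mathcal N$ by $p\cdot g=p\,g\,p(\infty)^{-1}$, and $px_g=x_{p\cdot g}$.

**(3.1.1) Theorem.** *Let $\omega$ be a disc with $\omega(\bar\Delta)\subset\Delta$. There is a finite positive measure $\beta$ on $\mathcal P$ such that, for all Borel densities $F\ge0$,*
$$\int F(x_g)\,d\mu(g)=\iint F(p\,U_\omega x_g)\,d\mu(g)\,d\beta(p).$$

### §3.2. A maximum principle.

Let $W$ be a finite dimensional Hermitian space, and let $H$ be a real density on $W$ which is smooth away from $0$. Its second derivatives are bounded, so its gradient is Lipschitz. For a $W$-valued analytic functional $\psi$, put
$$I(\psi)=\int H(\psi(x_g))\,d\mu(g).$$
By (1.3.3)(a), $I$ is continuously differentiable for the Hilbert norm. By (1.3.2), $I(\psi\circ\tilde u)=I(\psi)$ for $u\in L_{an}K$.

**(3.2.1) Lemma.** *Suppose that $I(\psi)=0$, and that $I(\psi\circ\tilde\gamma)\ge0$ for all $\gamma\in L_{an}G$. Let $v$ be holomorphic near $\bar\Delta$, with $\operatorname{Re}(v(z)/z)\ge0$ on the circle. Then the derivative of $I$ at $\psi$ in the direction $\psi\circ T(v)$ is nonnegative.*

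*Proof.* Write $y=\psi(x_g)$, and let $\partial$ denote the holomorphic derivative on $W$. For an operator $X$, and for $\xi,\eta\in L_{pol}\mathfrak g$, put
$$I_1(X)=\int\partial H(y)[\psi(Xx_g)]\,d\mu,\qquad I_2(\xi,\eta)=\int\partial^2H(y)[\psi(\xi x_g),\psi(\eta x_g)]\,d\mu .$$
The integrands are taken to be zero where $y=0$. We must show that $\operatorname{Re}I_1(T(v))\ge0$.

By (1.3.3)(a),
$$|I_1(X)|\le C\|\psi\|\,\|\psi X\|,\qquad|I_2(\xi,\eta)|\le C\|\psi\xi\|\,\|\psi\eta\|.$$
Because $\psi$ is analytic, $\|\psi J^a_{-l}\|$ and $\|\psi J^a_{-l}J^a_{n+l}\|$ decay exponentially as $l\to+\infty$, while $\|\psi J^a_l\|=O(l^{1/2})$. So the sums over $l$ below converge absolutely.

*Step 1.* Let $\xi\in L_{pol}\mathfrak k$. By (1.3.3)(b), the set where $y=0\ne\psi(\xi x_g)$ is null. Dominated convergence therefore gives, for small $\zeta\in\mathbb C$,
$$I(\psi e^{\zeta\xi})=2\operatorname{Re}\big(\zeta I_1(\xi)\big)+\operatorname{Re}\big(\zeta^2\Gamma(\xi,\xi)\big)+b|\zeta|^2+o(|\zeta|^2).$$
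Here $b$ is real, and $\Gamma(\xi,\eta)=I_1(\xi\eta)+I_2(\xi,\eta)$.

The left side is nonnegative, so $I_1(\xi)=0$. It depends only on $\operatorname{Im}\zeta$, so $\Gamma(\xi,\xi)=-b$ and the quadratic part is $2b(\operatorname{Im}\zeta)^2$. Thus $\Gamma(\xi,\xi)\le0$.

Euler's identity gives $I_1(1)=I(\psi)=0$. Hence $I_1$ vanishes on the whole affine algebra, and the complex bilinear form $\Gamma$ is symmetric. Writing $\xi=\xi_1+i\xi_2$ with $\xi_1,\xi_2\in L_{pol}\mathfrak k$, we conclude that
$$\Gamma(\xi,\xi^*)=-\Gamma(\xi_1,\xi_1)-\Gamma(\xi_2,\xi_2)\ge0,\qquad\xi\in L_{pol}\mathfrak g.\tag{3.2.2}$$

*Step 2.* For $n\ge-1$ and $x=x_g$, we have
$$\sum_{a,l}J^a_{n-l}x\otimes J^a_lx=k\,(L_nx\otimes x+x\otimes L_nx).\tag{3.2.3}$$
For $n=0$ this is the quadratic relation of Kostant, Kac and Peterson [KP]. To prove it, let $L_n^{(2)}$ be the Sugawara operator of the diagonal action on $V\otimes V$, and let $L_n'=L_n\otimes1+1\otimes L_n$. By (1.3.1), the operator on the left of (3.2.3) is $(2k+\check h)L^{(2)}_n-(k+\check h)L_n'$. The difference $L_n^{(2)}-L_n'$ commutes with the diagonal action and kills $\Omega\otimes\Omega$, so it kills $x_g\otimes x_g$. This proves (3.2.3).

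Since $\partial H$ is homogeneous of bidegree $(0,1)$, we have $\partial^2H(y)[y,\cdot\,]=0$. So (3.2.3) implies $\sum_{a,l}I_2(J^a_{n-l},J^a_l)=0$. By (1.3.1) and the symmetry of $\Gamma$,
$$2(k+\check h)\,I_1(L_n)=\sum_{a,l}\Gamma(J^a_{n-l},J^a_l),\qquad n\ge-1.\tag{3.2.4}$$

*Step 3.* By (3.2.2), the matrix $\sum_a\Gamma(J^a_l,J^a_{-l'})$ is positive semidefinite. By (3.2.4) with $n=0$, its trace is finite. It is therefore the Gram matrix of a square summable sequence $w_l$ in a Hilbert space.

Put $\tau(z)=\|\sum w_lz^{-l}\|^2$. This is a nonnegative integrable function on the circle, and the right side of (3.2.4) is the mean of $z^n\tau$. Only the $L_n$ with $n\ge-1$ occur in $T(v)$. Hence
$$2(k+\check h)\operatorname{Re}I_1(T(v))=\int_{S^1}\operatorname{Re}\frac{v(z)}z\ \tau(z)\,\frac{|dz|}{2\pi}\ \ge0.\qquad//$$

### §3.3. Proof of (3.1.1).

Fix $d\ge1$. Let $W$ be the quotient of $\hat V$ by the components of degree greater than $d$, and let $P_d$ be the group of $d$-jets at $\infty$ of maps to $G$. This group acts on $W$ and preserves $\sigma$. The algebraic homomorphism $P_d\to SL(W)$ has finite kernel, so the map $P_d\to\operatorname{End}W$ is proper. Let $Q$ be the closure of $\mathbb C\cdot P_d$ in $\operatorname{End}W$, and let $Q_1$ be its unit sphere.

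Map the region $\Delta\setminus\omega(\bar\Delta)$ conformally onto a round annulus. The preimages of the concentric circles bound an increasing family of domains. Their Riemann maps form a smooth family of discs $\omega_t$, defined on a common neighborhood of $\bar\Delta$, and we can arrange that $\omega_0=\omega$ and $\omega_1=\mathrm{id}$. Since the domains increase, $v_t=\dot\omega_t/\omega_t'$ satisfies the hypothesis of (3.2.1).

Let $X_t:V_{hyp}\to W$ be induced by $U_{\omega_t}$. It is onto. By (1.5.4) and the uniform bounds in (1.4.4), it is $C^1$ in $t$ for the Hilbert norm. For $H$ as in §3.2, put
$$R(t,q)=\frac{I(qX_t)}{\int|qX_tx_g|^2\,d\mu},\qquad q\in Q_1 .$$

We claim that $\min_qR(t,q)$ is nondecreasing in $t$. Since $R$ and $\partial_tR$ are continuous and $Q_1$ is compact, it suffices to show that $\partial_tR\ge0$ at each minimizer $q$.

Subtracting a multiple of $|\cdot|^2$ from $H$, we may assume that the minimum is zero. Then $I(q'X_t)\ge0$ for all $q'\in Q$. Put $\psi=qX_t$, and let $\gamma\in L_{an}G$. Apply the Iwasawa factorization ([PS], (8.1.1)) to the exterior of $\omega_t(\Delta)$. It gives $\gamma=(p\circ\omega_t)u$, where $u\in L_{an}K$ and $p$ is holomorphic near the closed exterior. By (1.5.3), $I(\psi\circ\tilde\gamma)$ is a positive multiple of $I(qpX_t)$, and $qp\in Q$. So (3.2.1) applies, and with (1.5.4) it proves the claim.

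Regard the functionals $H\mapsto I(qX_t)$ as nonzero positive measures on $\mathbb PW$. By the claim and the Hahn-Banach theorem, the normalized measure attached to $X_1$ lies in the closed convex hull of those attached to the $qX_0$. Hence there is a finite positive measure $\beta_d$ on $Q_1$ such that
$$\int H(X_1x_g)\,d\mu=\iint H(qX_0x_g)\,d\mu\,d\beta_d(q)\tag{3.3.1}$$
for all Borel densities $H\ge0$ on $W$.

Each $q\in Q$ satisfies $\sigma\circ q=c_q\sigma$ for a scalar $c_q$. If $c_q\ne0$, then $q\in c_qP_d$ by properness. If $c_q=0$, then $q$ maps into the hyperplane $\sigma=0$. The left side of (3.3.1) gives this hyperplane no mass, so such $q$ form a $\beta_d$-null set. After reweighting, we may therefore take $\beta_d$ to be a measure on $P_d$. For the same reason, $X_0x_g=0$ almost everywhere on the set where $\sigma(X_0x_g)=0$.

The vector $U_\omega x_g$ lies in $\mathcal C$. When its $\sigma$-component is nonzero, it is a multiple of $x_{g'}$ for some $g'\in\mathcal N$. Let $\mu'$ be the image of $|\sigma(U_\omega x_g)|^2d\mu(g)$ under $g\mapsto g'$. Then (3.3.1) says that $\mu=\beta_d*\mu'$ on $d$-jets.

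For fixed $d$, the positive measures solving this equation form a nonempty weakly closed set, and they all have the same finite mass. They satisfy $\iint|px_{g'}|_W^2\,d\mu'\,d\beta_d=\dim W$. The second moment matrix of $\mu'$ in $W$ is nonsingular, because $X_0$ is onto. So $\int\|p\|^2d\beta_d$ is bounded, and the set of solutions is compact.

These compact sets form an inverse system in $d$. Hence there is a measure $\beta$ on $G(\mathbb C[[z^{-1}]])$ with $\mu=\beta*\mu'$. Almost surely both $g'$ and $p\cdot g'$ converge on $|z|>1$, so $p$ does too. Thus $\beta$ is carried by $\mathcal P$. //

### §3.4. The sets $C(\varphi)$ are nested.

**(3.4.1) Corollary.** *If $\varphi$ and $\varphi'$ are discs in $\Sigma$ with $\varphi(\bar\Delta)\subset\varphi'(\Delta)$, then $C(\varphi')\subset C(\varphi)$.*

*Proof.* Write $\varphi=\varphi'\circ\omega$. It suffices to show that $\bar\nu_{\varphi',A'}\in C(\varphi)$ when $A'$ vanishes near $\varphi'(\bar\Delta)$. Choose $R>1$ so that $\varphi''(z)=\varphi'(Rz)$ is a disc near which $A'$ still vanishes. Then $\theta_{\varphi',A'}=\theta_{\varphi'',A'}\circ R^{-L_0}$.

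For $p\in\mathcal P$ we have $R^{-L_0}p=p_RR^{-L_0}$, where $p_R(z)=p(Rz)$ is an analytic loop. By (1.5.2) and (1.2.1)(a), $\theta_{\varphi'',A'}\circ p_R$ is a nonzero multiple of $\theta_{\varphi'',A}$, for some $A$ vanishing near $\varphi''(\bar\Delta)$. Therefore
$$\theta_{\varphi',A'}\circ p\circ U_\omega\in\mathbb C^*\,\theta_{\varphi'',A}\circ R^{-L_0}U_\omega=\mathbb C^*\,\theta_{\varphi,A}.$$
All operators here are at level $jk$, and they are compatible with $x\mapsto x^{\otimes j}$.

Now apply (3.1.1) to the integrand of (2.1.1), which is a density in $x_g$. It exhibits $\nu_{\varphi',A'}$ as an integral of positive multiples of measures $\nu_{\varphi,A}$. //

## §4. Existence and Uniqueness of $m_\Sigma$

### §4.1. Thin surfaces.

Metrize the probability measures on $\mathcal M\subset\mathbb P^{N-1}$ by duality with the functions $f$ whose supremum norm and Lipschitz constant are at most one.

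**(4.1.1) Proposition.** *We have $\operatorname{diam}C(\varphi)\le C\,\delta(\varphi)^\alpha$, with $C$ independent of $\varphi$.*

*Proof.* We may assume that $\delta(\varphi)<\delta\le1/2$, with $\delta$ small. By (2.1.3),
$$M=\sup_A\nu_{\varphi,A}(1)=\max_\rho\nu_{\varphi,\rho}(1)<\infty .$$
Given $\rho$, use (1.2.1)(c) to choose an admissible flat $A$ with holonomy conjugate to $\rho$ and $\|A\|<\delta$. Put $y_\zeta=y_{\zeta A}(g)$. This is entire in $\zeta$, and by the definition of $M$,
$$\int|y_\zeta|^\alpha d\mu\le Me^{k|\zeta|^2\delta^2}.$$

The function $|(y_\zeta-y_0)/\zeta|^\alpha$ is subharmonic. Its value at $1$ is therefore at most three times its mean over $|\zeta|=1/\delta$. Integrating against $\mu$ gives
$$\int|y_1-y_0|^\alpha d\mu\le6e^k\delta^\alpha M .$$
For $f$ as above, $y\mapsto f([y])|y|^\alpha$ is Hölder of exponent $\alpha$, with a constant independent of $f$. Hence
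$$\big|e^{k\|A\|^2}\nu_{\varphi,\rho}(f)-\nu_{\varphi,0}(f)\big|\le C\delta^\alpha M.\tag{4.1.2}$$

Take $f=1$ and maximize over $\rho$. This gives $M\le\nu_{\varphi,0}(1)+C\delta^\alpha M$, so $M\le2\nu_{\varphi,0}(1)$ for small $\delta$. Now (4.1.2) shows that every $\bar\nu_{\varphi,\rho}$ is within $C\delta^\alpha$ of $\bar\nu_{\varphi,0}$. //

### §4.2. Pinching.

Fix a disc $\varphi$. An *arc system* is a finite set of disjoint smooth arcs $e_i$, properly embedded in $S$, which cut $S$ into topological discs, together with an interior point $o_i$ on each arc. Parallel arcs are allowed.

Near $o_i$ choose a smooth chart in which $e_i$ is straight, and let $B_i(\epsilon)$ be the open $\epsilon$-ball about $o_i$. Put
$$Y_\epsilon=D\cup\bigcup_i\big(e_i\setminus B_i(\epsilon)\big).$$
This is $D$ with finitely many disjoint segments attached, each at one end. So it has a basis of neighborhoods of the form $\varphi'(\Delta)$, with $\varphi'$ a disc.

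**(4.2.1) Lemma.** *If $Y_\epsilon\subset\varphi'(\Delta)$, then $\delta(\varphi')^2\le C/|\log\epsilon|$, with $C$ independent of $\epsilon$ and $\varphi'$.*

*Proof.* Choose a subset of the arcs which cuts $S$ into a single disc. The dual loops freely generate $\pi_1S$.

For each chosen arc, let $\eta_i$ be a logarithmic cutoff. It equals $1$ on $B_i(\epsilon)$, it is supported in a fixed small ball about $o_i$, and its Dirichlet integral is $O(1/|\log\epsilon|)$. Let $\vartheta_i$ equal $\frac12d\eta_i$ on one side of $e_i$ and $-\frac12d\eta_i$ on the other. This one-form is smooth and closed on $\Sigma\setminus Y_\epsilon$, and it has integral $\pm1$ along the dual loop.

The $\vartheta_i$ have disjoint supports, so $d+\sum\xi_i\vartheta_i$ is flat for all $\xi_i\in\mathfrak k$. Every holonomy is obtained with the $\xi_i$ in a fixed bounded set. Restrict these connections to $\Sigma\setminus\varphi'(\Delta)$, whose inclusion in $S$ is a homotopy equivalence. //

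Let $C(Y_\epsilon)$ be the closure of the union of the $C(\varphi')$ with $Y_\epsilon\subset\varphi'(\Delta)$. By (3.4.1), the union is directed and is contained in $C(\varphi)$. The compact sets $C(Y_\epsilon)$ decrease as $\epsilon\downarrow0$. Their diameters tend to zero by (4.1.1) and (4.2.1). So they have exactly one common point.

**(4.2.2) Lemma.** *This point depends neither on the arc system nor on $\varphi$.*

*Proof.* If we add arcs to a system, $Y_\epsilon$ grows and $C(Y_\epsilon)$ shrinks. Hence the point does not change.

Given a system, add a parallel copy of every arc and then delete the original arcs. We can now put the originals back, slightly displaced and with arbitrary marked points and charts, and delete the copies. So the point depends only on the isotopy classes of the arcs, their endpoints being free on $\partial S$.

After duplicate and inessential arcs are deleted, any system can be enlarged to an ideal triangulation of the once-punctured surface. Any two such triangulations are related by a sequence of flips [Ha]. The arcs which a flip leaves fixed still cut $S$ into discs. Thus the point does not depend on the system. Call it $m(D)$.

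Suppose that $D$ lies in the interior of a second disc $D'$. Take an arc system for $D'$, and prolong its arcs across the annulus $D'\setminus D$. This gives a system for $D$ with $Y_\epsilon\subset Y_\epsilon'$, so $m(D)=m(D')$. Finally, any two discs contain small disjoint discs, and these lie in a common disc. //

### §4.3. Proof of (0.1.1), parts (a)–(c).

Let $m_\Sigma$ be the probability measure given by (4.2.2). It lies in $C(\varphi)$ for every $\varphi$, which is the existence statement in (a). Any other solution, once normalized, also lies in every $C(\varphi)$. These sets have arbitrarily small diameter, so the solution is unique.

Both $m_\Sigma$ and $\bar\nu_{\varphi,A}$ lie in $C(\varphi)$. Hence
$$\operatorname{dist}(\bar\nu_{\varphi,A},m_\Sigma)\le C\,\delta(\varphi)^\alpha$$
for every admissible $A$, which proves (b). Part (c) holds because all members of $C(\varphi)$ are absolutely continuous. //

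## §5. The Hitchin Connection

### §5.1. A formula for the inner product.

The integral $\langle\Psi,\Psi\rangle_\Sigma=m_\Sigma(f_\Psi)$ is finite, because $f_\Psi$ is continuous. It is positive for $\Psi\ne0$, by absolute continuity. Combining (0.1.1)(b) with (2.1.2), we obtain, for nonzero $\Psi$ and $\Psi'$,
$$\frac{\langle\Psi,\Psi\rangle_\Sigma}{\langle\Psi',\Psi'\rangle_\Sigma}=\lim_{\delta(\varphi)\to0}\frac{\|\psi_{\varphi,0}\|^2}{\|\psi'_{\varphi,0}\|^2}.\tag{5.1.1}$$

Let $o=\varphi(0)$. The map $\Psi\mapsto\psi_{\varphi,0}$ is pullback to the affine Grassmannian. By [BL], [KNR] and [LS], it identifies $\mathcal V_k(\Sigma)$ with the space of conformal blocks. These are the functionals on $V$ which vanish on $(\xi\circ\varphi)V$ for every regular map $\xi:\Sigma\setminus o\to\mathfrak g$. By (1.5.2), this vanishing holds for all $\xi$ holomorphic near $S$.

### §5.2. Proof of (0.1.1), part (d).

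Fix a disc $D_0$ in $\Sigma$. A holomorphic quadratic differential is determined by its restriction to $D_0$. So a neighborhood of $\Sigma$ in Teichmüller space is parametrized by a smooth family of complex structures which agree outside a compact subset of the interior of $D_0$. It suffices to treat a path $\Sigma_t$ in such a family.

Let $D\supset D_0$ be any disc. Its complement $S$, and therefore the number $\delta$, do not depend on $t$. Let $\varphi_t:\bar\Delta\to D$ be Riemann maps for the structures $\Sigma_t$, smooth in $t$, with $\varphi_t(0)=o$.

Near the circle, $v_t=\dot\varphi_t/\varphi_t'$ is a holomorphic vector field tangent to the circle. So $T(v_t)$ is skew-symmetric. By the Goodman-Wallach integration of the Virasoro algebra [GW], there are unitary operators $O_t$, preserving smooth vectors, such that
$$O_0=1,\qquad\dot O_t=O_tT(v_t),\qquad O_t\circ(\xi\circ\varphi_t)=(\xi\circ\varphi_0)\circ O_t .$$

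Let $\psi_0$ be a conformal block for $(\Sigma_0,\varphi_0)$. It is a bounded functional, by §1.5. Put $\psi_t=\psi_0\circ O_t$. This vanishes on $(\xi\circ\varphi_t)V$ for all $\xi$ holomorphic near $S$, so it is a conformal block for $(\Sigma_t,\varphi_t)$. It satisfies
$$\dot\psi_t=\psi_t\circ T(v_t),\qquad\|\psi_t\|=\|\psi_0\|.\tag{5.2.1}$$

We claim that $\psi_0\mapsto\psi_t$ is parallel transport, up to a scalar. Write $v_t=v_t'+w_t$, where $v_t'$ is meromorphic on $\bar\Delta$ with a pole only at $0$, and $w_t$ extends holomorphically over a neighborhood of $S$. The connection of [TUY] is defined, modulo scalars, by the equation $\dot\psi_t=\psi_t\circ T(v_t')$.

Vector fields regular on $\Sigma_t\setminus o$ act by scalars on conformal blocks [TUY]. By Runge's theorem they approximate $w_t$ uniformly near $S$. Since the blocks are bounded functionals, $T(w_t)$ also acts on them by a scalar. This proves the claim.

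Now let $\Psi_t$ and $\Psi_t'$ be parallel transports of two nonzero theta functions, taken with the same scalar. By (5.2.1), the ratio $\|\psi_{\varphi_t,0}\|^2/\|\psi'_{\varphi_t,0}\|^2$ does not depend on $t$, for every $D\supset D_0$. Let $D$ grow so that $\delta\to0$. By (5.1.1), the ratio
$$\langle\Psi_t,\Psi_t\rangle_{\Sigma_t}\big/\langle\Psi_t',\Psi_t'\rangle_{\Sigma_t}$$
does not depend on $t$. Thus parallel transport is an isometry up to scale. //
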